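# Superpolynomially Many Limit Cycles near Hyperbolic Polycycles and in Abel Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two restricted forms of Hilbert's sixteenth problem and show that neither admits a polynomial bound. Let $\Theta(n)=n^{\frac16\sqrt{\ln n/\ln\ln n}}$. For large $n$, there is an open set of hyperbolicity ratios such that every monodromic polycycle with $n$ saddles and these ratios has cyclicity at least $\Theta(n)$, in every family that splits its connections independently. Hence the elementary bifurcation numbers of the Hilbert–Arnold problem grow faster than every polynomial. We also prove that an Abel equation with trigonometric coefficients of degree $n$ can have $\Theta(n)$ limit cycles. Both results come from short compositions of squares, square roots and translations with many fixed points.

## 1. Introduction

This work is motivated by the local Hilbert–Arnold problem: how many limit cycles can be born from a polycycle in a generic $k$-parameter family of smooth vector fields on the sphere? For polycycles whose singular points are elementary, the maximum is denoted by $E(k)$. Ilyashenko and Yakovenko proved that $E(k)$ is finite [11], and Kaloshin proved that $E(k)\le 2^{25k^2}$ [12]. The general lower bounds are much smaller. Suitable polycycles with $n$ hyperbolic saddles generate $n$ limit cycles [3], or $n+1$ with one more parameter [6]. For generic hyperbolicity ratios, each cycle that is born has multiplicity at most $n$ [5].

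A second classical restriction is the Smale–Pugh problem on periodic solutions of Abel equations [7, 10]. Lins Neto showed that their number is unbounded [14], so one asks for the maximum $\mathcal A(d)$ when the coefficients are trigonometric polynomials of degree at most $d$. The lower bounds known to us are linear in $d$ [1, 9].

Recent preprints establish uniform finiteness for polynomial fields [21] and for the Hilbert–Arnold problem [25], which draws attention to the rate of growth. Smale asked for a polynomial bound in the case of polynomial vector fields [24]. The corresponding question for the two problems above is the following.

**Question 1.1.** Is $E(k)$ bounded by a polynomial in $k$? Is $\mathcal A(d)$ bounded by a polynomial in $d$?

We answer both parts in the negative. Put
$$\Theta(n):=n^{\frac16\sqrt{\ln n/\ln\ln n}} .$$
The following statements hold for all large $n$.

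1. Some composition of $n$ squares, square roots and translations has at least $\Theta(n)$ simple fixed points (Theorem 4.1).
2. For an open set of hyperbolicity ratios, a polycycle with $n$ saddles generates at least $\Theta(n)$ hyperbolic limit cycles (Theorem 5.1). In particular, $E(n)\ge\Theta(n)$ (Corollary 5.2).
3. $\mathcal A(n)\ge\Theta(n)$ (Theorem 6.1).

Our choice of scales resembles the method by which Lin, Tang and Zhang [13] construct steady states of reaction networks with one-dimensional stoichiometric subspaces. They reduce the problem to one variable, where the equation is a sum of monomials or a sum of logarithms $\sum\alpha_k\ln(\gamma_kz+d_k)$. They then place the constants at widely separated scales, so that selected terms decide the sign and the others are switched off. For instance, a large offset $d_k$ removes the influence of the $k$-th logarithm. We use a long hierarchy of such scales in Section 4, and large offsets in Sections 5 and 6.

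The closest earlier work is that of Liu, Qin and Sun [15]. They realize compositions of power maps and translations as limits of rescaled return maps along polycycles, and obtain polynomial fields of degree $D$ with at least a constant multiple of $D^{2.221}$ limit cycles. Their count is a fixed power of the number of saddles. Lundberg [16] obtains the exponent $4$ for polynomial fields by other methods. Such compositions also appear in the work of Mourtada [18] and Panazzolo [22].

Several of our tools are borrowed. Reading successive digits of a parameter by optimization goes back to the parametric shortest path constructions in [4, 19]; see [8] for the link with Newton polytopes. Extracting a coefficient by interpolation is Ben-Or's device [20]. Simulating formulas by commutators is in the spirit of [2], and Panov [23] showed that Poincaré maps of Abel equations are very flexible when the degree is unrestricted. The main new step is Lemma 4.3, where $q$ linear constraints are reused to read about $q^2$ digits.

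Section 2 recalls the definitions. Section 3 introduces words and their basic operations, and Section 4 constructs words with many fixed points. Sections 5 and 6 treat polycycles and Abel equations. Section 7 lists what remains open.

## 2. Background

### 2.1. Polycycles

Let $X_\mu$ be a $C^\infty$ family of vector fields on the sphere. Suppose that $X_0$ has a polycycle $\Gamma$ made of distinct hyperbolic saddles $p_1,\dots,p_n$ and connections from $p_i$ to $p_{i+1}$, with indices modulo $n$. We assume that $\Gamma$ is *monodromic*, i.e., a return map is defined on one of its sides. The *hyperbolicity ratio* $r_i(\mu)$ is the absolute value of the negative eigenvalue at $p_i$ divided by the positive one. We write $r_i=r_i(0)$.

Take a transversal $\Sigma_i$ to the connection leaving $p_i$, and put $\Sigma_0=\Sigma_n$. Choose a coordinate $x_i$ on $\Sigma_i$ that vanishes on the stable separatrix of $p_{i+1}$ and is positive on the monodromic side. Let $\beta_i(\mu)$ be the coordinate of the unstable separatrix of $p_i$. For small $x_{i-1}>0$, the transition from $\Sigma_{i-1}$ to $\Sigma_i$ has the form
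$$x_i=\beta_i(\mu)+D_i(x_{i-1},\mu),\tag{2.1}$$
where $D_i$ is smooth and positive. We use the following part of Mourtada's normal form.

**Theorem 2.1** ([18]; see also [17]). *There are constants $A_i>0$ such that, as $(x,\mu)\to(0^+,0)$,*
$$D_i(x,\mu)=(A_i+o(1))\,x^{r_i(\mu)},\qquad \partial_xD_i(x,\mu)=(r_iA_i+o(1))\,x^{r_i(\mu)-1}.$$

The family *splits the connections independently* if $\mu\mapsto(\beta_1,\dots,\beta_n)$ is a submersion at $0$. The *cyclicity* of $\Gamma$ is the supremum of the numbers $N$ such that, along some sequence $\mu\to0$, the field $X_\mu$ has $N$ limit cycles converging to $\Gamma$ in the Hausdorff metric. The number $E(k)$ is the maximal cyclicity of a nontrivial elementary polycycle in a generic $k$-parameter family. Hyperbolic saddles are elementary.

### 2.2. Abel equations

We consider
$$\dot y=A(t)y^3+B(t)y^2+C(t)y,\tag{2.2}$$
where $A,B,C$ are real trigonometric polynomials of degree at most $d$. A *limit cycle* is an isolated $2\pi$-periodic solution. We let $\mathcal A(d)$ be the supremum of the number of limit cycles of (2.2).

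## 3. Words in squares, square roots and translations

**Definition 3.1.** A *letter* is one of the maps $x\mapsto x^2$, $x\mapsto\sqrt x$, $x\mapsto x+b$ with $b\in\mathbb R$. It is defined at those $x>0$ where its value is positive. A *word* of length $n$ is a composition of $n$ letters. It is *balanced* if it has equally many squares and square roots.

A word is increasing and analytic on its domain, and its inverse is a word of the same length. A fixed point $x$ of $w$ is *simple* if $w'(x)\ne1$.

**Example 3.2.** Associate with the three letters the mass-action equations
$$\dot x_i=x_i(x_{i-1}^2-x_i),\qquad \dot x_i=x_i(x_{i-1}-x_i^2),\qquad \dot x_i=x_i(x_{i-1}+b-x_i).$$
Each comes from a network with a one-dimensional stoichiometric subspace, as in [13], with $X_{i-1}$ as a catalyst. The fixed points of a word correspond to the positive steady states of the feedback loop formed by these networks.

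Put $\xi=1/x$ and $\partial=\xi\,\frac{d}{d\xi}$. For $u,v\in\mathbb R[\xi]$, let $[u,v]=u\,\partial v-v\,\partial u$.

**Definition 3.3.** A polynomial $u\in\mathbb R[\xi]$ is *realized at length $n$* if there are an integer $p\ge1$ and a family of words $w_\epsilon$ with
$$w_\epsilon(x)=x+\epsilon^p\,x\,u(1/x)+O(\epsilon^{p+1}).\tag{3.1}$$
Here $w_\epsilon$ consists of a fixed sequence of at most $n$ letters, whose translation constants are polynomials in $\epsilon$ vanishing at $0$.

The function $w_\epsilon(x)$ is analytic near $\{0\}\times(0,\infty)$, so (3.1) is locally uniform and may be differentiated. Since $w_0$ is the identity, $w_\epsilon$ is balanced.

**Lemma 3.4.** *Let $u$ and $v$ be realized at lengths $n$ and $n'$.*

*(a) For $c\in\mathbb R$, the polynomial $cu$ is realized at length $n$.*

*(b) $u+v$ is realized at length $n+n'$.*

*(c) $[u,v]$ is realized at length $2(n+n')$.*

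*(d) If $\Lambda$ is a positive integer and $1\le e<2^\Lambda$, then $\xi^e$ is realized at length $4\Lambda^3$.*

*Proof.* Let $w_\epsilon=x+\epsilon^pU(x,\epsilon)$ and $\tilde w_\epsilon=x+\epsilon^{p'}V(x,\epsilon)$ realize $u$ and $v$.

(a) Rescale $\epsilon$, and invert the word if $c<0$.

(b) Take $w_{\epsilon^{p'}}\circ\tilde w_{\epsilon^p}$.

(c) We have
$$\begin{aligned}\tilde w_\epsilon\circ w_\epsilon-w_\epsilon\circ\tilde w_\epsilon&=\epsilon^{p'}\big(V(x+\epsilon^pU,\epsilon)-V\big)-\epsilon^p\big(U(x+\epsilon^{p'}V,\epsilon)-U\big)\\&=\epsilon^{p+p'}(UV_x-VU_x)|_{\epsilon=0}+O(\epsilon^{p+p'+1}).\end{aligned}$$
The leading coefficient is $-x[u,v]$. The map $(w_\epsilon\circ\tilde w_\epsilon)^{-1}$ has derivative $1+O(\epsilon)$. Hence $(w_\epsilon\circ\tilde w_\epsilon)^{-1}\circ\tilde w_\epsilon\circ w_\epsilon$ realizes $-[u,v]$, and (a) applies.

(d) For $e=2^j$, the word $(x^e+e\epsilon)^{1/e}$ has length $2j+1\le2\Lambda$ and realizes $\xi^e$. A general $e$ is a sum of at most $\Lambda$ distinct powers of two. Combine them along a binary tree of depth at most $\lceil\log_2\Lambda\rceil$, using $[\xi^a,\xi^b]=(b-a)\xi^{a+b}$. At each step $a\ne b$, because their binary digits are disjoint. By (c), the length is at most $2\Lambda\cdot\Lambda\cdot2\Lambda$. ∎

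Brackets also give ordinary products, up to a power of $\xi$.

**Definition 3.5.** Fix $\Lambda$. A polynomial $u$ has *type* $(\ell,\delta)$, where $\delta\geq 2$, if $\xi^au$ is realized at length $4\Lambda^3\ell$ for every integer $a$ with $\delta-1\le a\le2^\Lambda-\delta$.

**Lemma 3.6.** *A monomial $c\,\xi^e$ with $e\ge0$ has type $(1,e+2)$. If $u$ and $v$ have types $(\ell,\delta)$ and $(\ell',\delta')$, then $u+v$ has type $(\ell+\ell',\max(\delta,\delta'))$, and $uv$ has type $(4(\ell+\ell'),\delta+\delta')$.*

*Proof.* The first two claims follow from Lemma 3.4. For the third, note that $[\xi^au,\xi^bv]=\xi^{a+b}\big((b-a)uv+[u,v]\big)$. Therefore
$$2\,\xi^{a+b+1}uv=[\xi^au,\xi^{b+1}v]-[\xi^{a+1}u,\xi^bv].$$
Given $h$ with $\delta+\delta'-1\le h\le2^\Lambda-\delta-\delta'$, put $a=h-\delta'$ and $b=\delta'-1$. Then $a+b+1=h$. The exponents $a,a+1$ are admissible for $u$, and $b,b+1$ are admissible for $v$. Lemma 3.4 completes the proof. ∎

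Multiplying along a balanced binary tree, we obtain the following consequence:
$$\text{a product of at most $L$ factors of types $(\ell,\delta_i)$ has type $\big(4L^3\ell,\ \textstyle\sum_i\delta_i\big)$.}\tag{3.2}$$

## 4. Words with many fixed points

**Theorem 4.1.** *Let $0<c<1/\sqrt{27}$. For all large $n$, there is a balanced word of length $n$ with at least $n^{c\sqrt{\ln n/\ln\ln n}}$ simple fixed points.*

Since $1/6<1/\sqrt{27}$, words of length $n-1$, or of length $\lfloor n/2\rfloor$, can have $\Theta(n)$ simple fixed points when $n$ is large.

### 4.1. A polynomial with many sign changes

Fix an integer $q\ge2$ and set
$$L=q(q+1),\quad W=L^q,\quad R=4W,\quad K=R^{L+3},\quad K_i=K^{L-i}\ \ (1\le i\le L).$$
All congruences below are modulo $q$.

We define a forest. Its nodes are the nonempty sequences $\nu=(i_1,\dots,i_s)$ in $\{1,\dots,L\}$ in which each entry is at least $q+1$ smaller than the preceding one. The *label* of $\nu$ is $|\nu|=i_s$. The roots are $(1),\dots,(L)$. The children of $\nu$ are the sequences $\nu j$ with $1\le j\le|\nu|-q-1$. Every node has $s\le q$ and is determined by its set of entries. So there are at most $L^q=W$ nodes.

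**Example 4.2.** For $q=2$ there are six roots. The roots $(4),(5),(6)$ have one, two and three children respectively, and there are no other nodes.

An *assignment* $y$ gives each node a digit $y_\nu\in\{0,\dots,W-1\}$. Its *totals* are
$$G_c(y)=\sum_{|\nu|\equiv c}y_\nu\qquad(0\le c<q).$$
Each total is less than $W^2$. Thus the totals are determined by the integer
$$\gamma(y)=\sum_cG_c(y)W^{2c}\in[0,W^{2q}).$$

For a string $a\in\{0,\dots,W-1\}^L$, put
$$\lambda(a)=\sum_{j=1}^La_jR^{-j},\qquad \omega_p(a)=\sum_{j<p}a_jR^{p-j}\quad(1\le p\le L).$$
Distinct strings have distinct values of $\lambda$. Since $(W-1)/(R-1)<1/4$, we have
$$R^p\lambda(a)=\omega_p(a)+a_p+\eta_p,\qquad 0\le\eta_p<\tfrac14,\qquad 0\le\omega_p(a)<R^L.\tag{4.1}$$
Let $y^a$ be the assignment $y^a_\nu=a_{|\nu|}$.

For real $\lambda$, define the *score* of $y$ as follows, where $i$ stands for $|\nu|$:
$$S_\lambda(y)=\sum_\nu\Big(K_i\,(2R^i\lambda\,y_\nu-y_\nu^2)+2y_\nu\sum_{p<i,\ p\equiv i}K_p\,\omega_p(y_{\nu1},y_{\nu2},\dots)\Big).$$
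This is well defined. Indeed, $p<i$ and $p\equiv i$ give $p\le i-q$, so $\omega_p$ involves only children $\nu j$ with $j\le i-q-1$.

**Lemma 4.3.** *If $y\ne y^a$ and $\gamma(y)=\gamma(y^a)$, then $S_{\lambda(a)}(y)\le S_{\lambda(a)}(y^a)-\frac14$.*

*Proof.* The quantity
$$\sum_\nu2y_\nu\sum_{1\le p\le L,\ p\equiv|\nu|}K_p\,\omega_p(a)$$
depends on $y$ only through its totals. So we may subtract it from $S_{\lambda(a)}$. By (4.1), what remains is $S'+S''-S'''$, where
$$\begin{aligned}
S'(y)&=\sum_\nu K_i\big(2(a_i+\eta_i)y_\nu-y_\nu^2\big),\\
S''(y)&=\sum_\nu\ \sum_{p<i,\ p\equiv i}2K_p\,y_\nu\big(\omega_p(y_{\nu1},y_{\nu2},\dots)-\omega_p(a)\big),\\
S'''(y)&=\sum_\nu\ \sum_{p>i,\ p\equiv i}2K_p\,y_\nu\,\omega_p(a).
\end{aligned}$$
Let $h$ be the smallest label of a node at which $y$ differs from $y^a$.

If $y_\nu=a_i+\Delta$ with $\Delta\ne0$, the corresponding term of $S'$ drops by $K_i(\Delta^2-2\eta_i\Delta)\ge K_i/2$. Hence
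$$S'(y)\le S'(y^a)-K_h/2 .$$

Now consider the terms of $S''$ and $S'''$ with $p\le h$. In $S''$, such a term vanishes for both assignments, because all children with label below $p$ carry the digits of $a$. In $S'''$, it is the same for both assignments, because $i<p\le h$.

There are at most $WL$ other terms. By (4.1), each changes by at most $2WR^LK_h/K$. The total change is therefore at most
$$2W^2LK_h/R^3\le K_h/32 .$$
Since $K_h\ge1$, the lemma follows. ∎

**Lemma 4.4.** *There is a polynomial $f\in\mathbb R[\xi]$ with the following properties.*

*(a) It takes alternating nonzero signs at some increasing sequence of $W^{q^2-q-1}+1$ positive points.*

*(b) For every $\Lambda$, it has type $\big(W^{3q}(4L^3)^{q+1},\ W(K^L+2)\big)$.*

*Proof.* By the pigeonhole principle, there are an integer $\gamma_0$ and a set $\mathcal S$ of at least $W^{L-2q}=W^{q^2-q}$ strings with $\gamma(y^a)=\gamma_0$ for all $a\in\mathcal S$. Order $\mathcal S$ by the value of $\lambda$.

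Choose independent uniform signs $\sigma_{\nu,z}\in\{\pm1\}$, one for each node and digit, and put $\sigma(y)=\prod_\nu\sigma_{\nu,y_\nu}$. For $a\ne a'$, the signs $\sigma(y^a)$ and $\sigma(y^{a'})$ differ with probability $1/2$. So we can fix the signs in such a way that $\sigma(y^a)$ changes at least $(|\mathcal S|-1)/2\ge W^{q^2-q-1}$ times along $\mathcal S$.

Write $S_\lambda(y)=S_0(y)+\lambda e(y)$, where $e(y)=\sum_\nu2K_iR^iy_\nu$ is a nonnegative integer. Choose $\tau$ with $\tau^{1/4}>W^W$, and define
$$F(\xi,t)=\sum_y\sigma(y)\,\tau^{S_0(y)}\,\xi^{e(y)}\,t^{\gamma(y)}.$$
Let $f(\xi)$ be the coefficient of $t^{\gamma_0}$ in $F$.

(a) At $\xi=\tau^{\lambda(a)}$ with $a\in\mathcal S$, the terms of $f$ are $\sigma(y)\tau^{S_{\lambda(a)}(y)}$ with $\gamma(y)=\gamma_0$. There are at most $W^W$ of them. By Lemma 4.3, the term of $y^a$ exceeds the sum of the others in absolute value. So $f$ has the sign $\sigma(y^a)$ at this point, which proves (a).

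(b) Put
$$\theta_{ij}=2\sum_{j<p<i,\ p\equiv i}K_pR^{p-j}.$$
For a node $\nu$ with label $i\equiv c$, $0\le c<q$, and a real number $\theta$, define recursively
$$F_\nu(\theta)=\sum_{z=0}^{W-1}\sigma_{\nu,z}\,\tau^{\theta z-K_iz^2}\,t^{zW^{2c}}\,\xi^{2K_iR^iz}\prod_{1\le j\le i-q-1}F_{\nu j}(z\,\theta_{ij}).$$
The score couples a node with its child $\nu j$ by the term $\theta_{ij}y_\nu y_{\nu j}$. So expanding the products gives $F=\prod_{i=1}^LF_{(i)}(0)$.

Fix a real value of $t$. Each $F_\nu(\theta)$ is a sum of $W$ products of at most $L$ factors, and each exponent $2K_iR^iz$ is at most $K^L$. Suppose the subtree of $\nu$ has $m_\nu$ nodes and $s$ levels. By Lemma 3.6, (3.2) and induction on $s$, the polynomial $F_\nu(\theta)$ has type
$$\big((4L^3W)^s,\ m_\nu(K^L+2)\big).$$
Hence $F(\cdot,t)$ has type $\big(4L^3(4L^3W)^q,\ W(K^L+2)\big)$.

Finally, $F$ has degree less than $W^{2q}$ in $t$. By Lagrange interpolation, $f$ is a real linear combination of the polynomials $F(\cdot,t)$ for $t=1,\dots,W^{2q}$. This proves (b). ∎

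### 4.2. Proof of Theorem 4.1

*Proof.* Let $\delta=W(K^L+2)$, and let $\Lambda$ be the least integer with $2^\Lambda\ge2\delta$. Then $\Lambda=O(L^2\ln W)$ is polynomially bounded in $q$, and $(4L^3)^{q+1}\le W^8$. By Lemma 4.4(b), the polynomial $\xi^\delta f$ is realized at length $n_q-1$, where
$$n_q=W^{3q+C_0}$$
and $C_0$ is an absolute positive integer.

Take a compact interval $I\subset(0,\infty)$ containing the reciprocals of the points in Lemma 4.4(a). For small $\epsilon>0$, the word $w_\epsilon$ is defined on $I$. By (3.1), the function $w_\epsilon(x)-x$ alternates in sign at these reciprocals. This analytic function has finitely many critical values on $I$. So, after appending a suitable small translation, the signs are unchanged and all zeros in $I$ are simple. We obtain a balanced word of length at most $n_q$ with at least $W^{q^2-q-1}$ simple fixed points.

Given a large $n$, take the largest $q$ with $n_q\le n$, and pad the word with trivial translations. Since $\ln W\sim2q\ln q$, we have
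$$\ln n\sim6q^2\ln q,\qquad \ln\ln n\sim2\ln q .$$
Therefore
$$\frac{\ln W^{q^2-q-1}}{\ln n}\sim\frac q3\sim\sqrt{\frac{\ln n}{27\ln\ln n}},$$
and the theorem follows. ∎

## 5. Cyclicity of hyperbolic polycycles

**Theorem 5.1.** *For all large $n$, there is a nonempty open set $U_n\subset\mathbb R_{>0}^n$ with the following property. Let $\Gamma$ be a monodromic polycycle with $n$ hyperbolic saddles and $(r_1,\dots,r_n)\in U_n$. Then $\Gamma$ has cyclicity at least $\Theta(n)$ in every smooth family that splits its connections independently. The limit cycles obtained are hyperbolic.*

**Corollary 5.2.** *For all large $k$, we have $E(k)\ge\Theta(k)$.*

Since $U_n$ is open, Theorem 5.1 holds for ratios avoiding any prescribed proper algebraic set. In particular, the linear bound on multiplicities in [5] does not extend to the number of cycles.

### 5.1. Proof of Theorem 5.1

*Proof.* By Theorem 4.1, there is a balanced word of length $n-1$ with $N\ge\Theta(n)$ simple fixed points in the interior of a compact interval $I$ of its domain. Write its letters as $y\mapsto y^{\hat r_i}+b_i$, where $\hat r_i\in\{\frac12,1,2\}$ and $\prod\hat r_i=1$.

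For $(r_1,\dots,r_{n-1})$ close to $(\hat r_1,\dots,\hat r_{n-1})$, define $w_r(y_0)=y_{n-1}$ by
$$y_i=y_{i-1}^{r_i}+b_i\qquad(1\le i\le n-1).$$
All $y_i$ are still positive for $y_0\in I$, and $w_r$ still has $N$ simple fixed points in the interior of $I$. Let $U_n$ consist of the vectors in such an open neighborhood, extended by a coordinate $r_n$, that satisfy
$$\tfrac34<\rho:=r_1\cdots r_{n-1}<1,\qquad \tfrac32<r_n<3 .$$
This set is open and nonempty.

Now let $\Gamma$ be as in the theorem. After restricting to a subfamily, we may take $\beta=(\beta_1,\dots,\beta_n)$ as the parameter. Then $r_i(\beta)=r_i+O(|\beta|)$.

*Choice of scales.* For small $s>0$, put $s_0=s$ and $s_i=A_is_{i-1}^{r_i}$ for $1\le i\le n-1$. So $s_{n-1}$ is a constant multiple of $s^\rho$. Define $z$ by
$$r_nA_nz^{r_n-1}s_{n-1}=s .\tag{5.1}$$
Then $z$ is a constant multiple of $s^{(1-\rho)/(r_n-1)}$, and this exponent lies in $(0,\frac12)$. Hence $z\to0$ and $s_{n-1}/z\to0$ as $s\to0$. The offset $z$ will make the last saddle act linearly.

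*Choice of parameters.* Set
$$\beta_i=s_ib_i\quad(1\le i\le n-2),\qquad \beta_{n-1}=z+s_{n-1}b_{n-1}.$$
Choose $\beta_n\in[-z,0]$ such that
$$\beta_n+D_n(z,\beta)=0 .\tag{5.2}$$
This is possible by the intermediate value theorem. Indeed, the left side is positive at $\beta_n=0$. For small $s$ it is negative at $\beta_n=-z$, by Theorem 2.1 and $r_n>1$.

The norm $|\beta|$ is bounded by a positive power of $s$. Thus $x^{r_i(\beta)}/x^{r_i}\to1$ whenever $x$ is comparable to a fixed positive power of $s$.

*The return map.* Start at $x_0=sy_0$ with $y_0\in I$. By (2.1), Theorem 2.1 and induction, uniformly in $y_0$,
$$x_i=s_i(y_i+o(1))\quad(i\le n-2),\qquad x_{n-1}=z+s_{n-1}(y_{n-1}+o(1)).$$
By (5.2), the mean value theorem and (5.1),
$$x_n=D_n(x_{n-1},\beta)-D_n(z,\beta)=s\,(y_{n-1}+o(1)).$$
So the return map $P_s$ satisfies $P_s(sy)/s\to w_r(y)$ uniformly on $I$.

The derivatives also converge uniformly. By Theorem 2.1 and (5.1),
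$$P_s'(sy_0)=(1+o(1))\,\frac{s}{s_{n-1}}\prod_{i=1}^{n-1}r_i\,y_{i-1}^{r_i-1}\,\frac{s_i}{s_{i-1}}=(1+o(1))\,w_r'(y_0).$$
Therefore, for small $s$, the map $P_s$ has $N$ simple fixed points. They give $N$ distinct hyperbolic limit cycles. As $s\to0$, we have $\beta\to0$ and all $x_i\to0$, so these cycles converge to $\Gamma$. ∎

### 5.2. Proof of Corollary 5.2

*Proof.* We first construct a polycycle with prescribed ratios in $U_k$; compare [3]. Take a strictly convex polygon with vertices $p_1,\dots,p_k$. Let $l_i$ be an affine function that vanishes on the side $[p_i,p_{i+1}]$ and is positive inside. Let $a_i$ be an affine function that is positive on this side. Put
$$X=\sum_{i=1}^k a_i\Big(\prod_{j\ne i}l_j\Big)(p_{i+1}-p_i).$$
Each open side is an orbit from $p_i$ to $p_{i+1}$. Each $p_i$ is a hyperbolic saddle, whose eigenvalues are a fixed positive multiple of $a_i(p_i)$ and a fixed negative multiple of $a_{i-1}(p_i)$. The values of each $a_i$ at the two ends of its side are arbitrary positive numbers. So all ratios occur. Cut $X$ off outside a large disc and regard it as a field on the sphere.

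Let $Y_i$ be a nonnegative bump function times a constant field transverse to the $i$-th side, supported in a small flow box centered on that side. For the family $X+\sum\mu_iY_i$, the Melnikov formula shows that $\partial\beta/\partial\mu$ at $0$ is diagonal with nonzero entries.

Every sufficiently close $k$-parameter family has a parameter value at which all $\beta_i$ vanish. At this value the splitting is still independent, and the ratios still lie in $U_k$. So Theorem 5.1 applies to an open set of families, which contains generic ones. ∎

## 6. Abel equations with trigonometric coefficients

**Theorem 6.1.** *For all large $d$, we have $\mathcal A(d)\ge\Theta(d)$.*

### 6.1. Proof of Theorem 6.1

We use the maps $T_b(u)=u+b$ and $Q_c(u)=\sqrt{u^2+c}$, each defined at those $u>0$ where its value is positive. A *chain* of length $d$ is a composition of $d$ such maps, followed by a dilation $u\mapsto au$ with $a>0$.

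**Lemma 6.2.** *On a compact subinterval of its domain, a word of length $n$ is a uniform limit of chains of length $2n$.*

*Proof.* As $\lambda\to\infty$, locally uniformly for $u>0$,
$$2\lambda\,T_{-\lambda}(Q_{\lambda^2}(u))\to u^2,\qquad Q_{-\lambda^2}\big(T_\lambda(u/2\lambda)\big)\to\sqrt u .$$
All intermediate values are positive. Replace each square and square root by these approximations. Then move the dilations to the end, using $T_b(au)=aT_{b/a}(u)$ and $Q_c(au)=aQ_{c/a^2}(u)$. Pad with $T_0$ if necessary. ∎

**Lemma 6.3.** *On a compact subinterval $I$ of its domain, a chain of length $d$ is a uniform limit of Poincaré maps of equations (2.2) of degree at most $d$, written in coordinates proportional to $1/y$.*

*Proof.* Let the $j$-th map of the chain be $T_{b_j}$ or $Q_{c_j}$. Put $c_j=0$ in the first case and $b_j=0$ in the second. Write the final dilation factor as $e^{-2\pi\kappa}$. Let
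$$\varphi(t)=-1-\cos(dt),\qquad t_j=\frac{(2j-1)\pi}d,\qquad J_j=\Big[t_j-\frac\pi d,\ t_j+\frac\pi d\Big].$$
For $M>0$, put $I_M=\int_{J_1}e^{M\varphi}\,dt$ and $k_M=e^{M\varphi}/I_M$. Then $k_M$ has integral $1$ on each $J_j$. On $J_j$, the function $\varphi$ has its unique maximum at $t_j$. Hence, for every continuous $\psi$,
$$\int_{J_j}|\psi(t)-\psi(t_j)|\,k_M(t)\,dt\to0\qquad(M\to\infty).\tag{6.1}$$

By interpolation, choose trigonometric polynomials $\hat A,\hat B$ of degree at most $d$ with $\hat A(t_j)e^{2\kappa t_j}=c_j$ and $\hat B(t_j)e^{\kappa t_j}=b_j$. In (2.2), take
$$A=-\frac{\hat A}{2I_{2M}},\qquad B=-\frac{\hat B}{I_M},\qquad C=M\varphi'+\kappa .$$
The substitution $y=e^{M\varphi+\kappa t}/u$ gives
$$\dot u=\frac{\hat A\,e^{2\kappa t}\,k_{2M}}{2u}+\hat B\,e^{\kappa t}\,k_M .\tag{6.2}$$
In the coordinate $e^{-2M}/y$, the Poincaré map of (2.2) is $u(0)\mapsto e^{-2\pi\kappa}u(2\pi)$.

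Fix a compact subinterval of $(0,\infty)$ whose interior contains all intermediate values of the chain on $I$. As long as $u$ stays in this interval, (6.1) and (6.2) give the following estimates, uniformly for $t\in J_j$. Here $t^-$ is the left end of $J_j$.

- If $c_j=0$, then $u(t)=u(t^-)+b_j\int_{t^-}^tk_M+o(1)$.
- If $b_j=0$, then $u(t)^2=u(t^-)^2+c_j\int_{t^-}^tk_{2M}+o(1)$.

The integrals increase from $0$ to $1$. By induction on $j$, for large $M$ the solution never leaves the chosen interval, and the transition across $J_j$ converges uniformly to the $j$-th map of the chain. ∎

*Proof of Theorem 6.1.* By Theorem 4.1, there is a word $w$ of length $\lfloor d/2\rfloor$ with $N\ge\Theta(d)$ simple fixed points. Surround them by disjoint intervals such that $w(u)-u$ has opposite signs at the two ends of each.

By Lemmas 6.2 and 6.3, some equation (2.2) of degree at most $d$ has a Poincaré map $P$, defined on all these intervals, for which $P(u)-u$ has the same signs at the ends. The function $P(u)-u$ is analytic and not identically zero on each interval. So it has an isolated zero in each of them, and we obtain $N$ limit cycles. ∎

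## 7. Discussion

Our results exclude polynomial bounds but do not determine the order of growth. For large $k$ we now have
$$k^{\frac16\sqrt{\ln k/\ln\ln k}}\le E(k)\le2^{25k^2},$$
and we do not know whether words of length $n$ can have exponentially many fixed points.

The set $U_n$ comes from a perturbation argument and is very small. It would be interesting to know the cyclicity for ratios drawn at random from a fixed interval. Finally, the proof of Theorem 6.1 uses a large coefficient $C(t)$. It does not cover the subfamily $C\equiv0$, for which we leave the question of a polynomial bound open.
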